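# Near-Optimal Compression and Direct Sums for Quantum Communication

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that any two-party quantum protocol that sends $q$ qubits and has quantum information cost $I$ can be simulated, with small constant error, by an entanglement-assisted protocol that sends $(I+1)\,\mathrm{polylog}(q)$ qubits. The number of rounds and the input state are arbitrary. Earlier simulations lose a factor polynomial in the number of rounds, and a known separation shows that some power of $\log q$ must be lost.

It follows that entanglement-assisted quantum communication complexity obeys a near-optimal direct sum theorem: computing $n$ copies of any function of complexity $Q$ takes $\Omega(nQ/\mathrm{polylog}(nQ))$ qubits. We obtain similar bounds for relations, for arbitrary input distributions, and for the parity of the $n$ values.

## 1 Introduction

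Suppose two parties hold a long conversation in which each message tells the listener almost nothing new. Can a short conversation have the same effect?

Braverman and Rao [BR11] showed that a single classical message costs little more than the information it gives the listener. Their simulation has an overhead for each message. The overhead disappears when many conversations run side by side, which proves that information cost equals amortized communication. The difficult case is a single conversation with many more rounds than bits of information. In this work we settle that case for quantum communication, up to a polylogarithmic factor.

The quantum counterpart of the Slepian–Wolf theorem is state redistribution [DY08]. In the limit of many copies, sending a register $C$ to a receiver who holds $B$, while keeping all correlations with a reference $R$, costs $\frac12 I(C;R|B)$ qubits per copy. Touchette [Tou15] defined the quantum information cost of a protocol as the sum of these quantities, and showed that it characterizes amortized quantum communication (see also [DDPT26]). He also compressed single runs, one message at a time, with a loss polynomial in the number of rounds. A protocol that sends $q$ qubits may have $q$ rounds, and then this saves nothing.

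## 2 Consequences in Quantum Communication Complexity

Let $f$ be a function or relation with a finite set of legal input pairs $(x,y)$. The players may share entanglement, and Bob gives the answer. We consider the following measures.

- $Q_\rho(f)$ is the number of qubits needed to compute $f$ with error at most $\rho$ on every legal input.
- $Q^n_\rho(f)$ is the number needed for $n$ legal inputs, with error at most $\rho$ in each coordinate. A lower bound on it also applies when all answers must be correct together.
- $Q^\mu_\rho(f)$ and $Q^{\mu,n}_\rho(f)$ are the average-case versions, with inputs drawn independently from $\mu$.

We omit $\rho$ when it is $1/3$. Clearly $Q^n(f)\le nQ(f)$, and the *direct sum* problem asks how nearly tight this is.

For classical protocols with communication $C$ and information $I$, Barak, Braverman, Chen and Rao [BBCR10] gave a simulation with $\tilde O(\sqrt{IC})$ bits, and hence a direct sum theorem with a factor of about $\sqrt n$. Braverman [Bra12] gave one with $2^{O(I)}$ bits. Ganor, Kol and Raz [GKR15] showed that a bound in terms of $I$ alone must be exponential.

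For quantum protocols, direct sum and direct product theorems are known for one-way communication (see [JK21]), for a bounded number of rounds [Tou15], and for particular lower bound methods [She12] or functions [YZ26]. For Boolean functions, communication is at most exponential in quantum information complexity [BGKMT15], and such a gap occurs for a fixed input distribution [ATYY17].

### 2.1 Our Results

Throughout, $b$ denotes an absolute constant. We have not tried to optimize it.

**Theorem 1 (Compression).** *Let $\pi$ be a quantum protocol that sends $q\ge1$ qubits and has information cost $I$ on a given input state. For every $0<\varepsilon<1/2$ there is an entanglement-assisted protocol that sends*
$$O\big(\varepsilon^{-2}(I+1)\log^b(q/\varepsilon)\big)$$
*qubits, and whose output on that state, taken jointly with the reference, is within trace distance $\varepsilon$ of the output of $\pi$.*

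The bound does not depend on the size of the inputs or on the entanglement used by $\pi$. It is optimal apart from the value of $b$ and the dependence on $\varepsilon$. Indeed, the function of Rao and Sinha [RS15] has a protocol with $q=2^{O(k)}$ and $I=O(\log k)$, and Anshu, Touchette, Yao and Yu [ATYY17] proved that it needs $\Omega(k^{1/5})$ qubits.

**Theorem 2 (Direct Sum).** *Let $f$ be a relation, $q\ge 1$ and $0<\varepsilon<1/2$. If $Q^n_\rho(f)\le q$, then*
$$Q_{\rho+\varepsilon}(f)=O\big(\varepsilon^{-2}(q/n+1)\log^b(q/\varepsilon)\big).$$
*The same holds with $Q^{\mu,n}_\rho$ and $Q^\mu_{\rho+\varepsilon}$, for every $\mu$. For every total or partial function with $Q(f)\ge1$,*
$$Q^n(f)=\Omega\left(\frac{nQ(f)}{\log^b(2nQ(f))}\right).$$

Let $f^{\oplus n}$ denote the parity of $n$ values of a Boolean function $f$.

**Corollary 3.** *If $Q(f)\ge 1$, then $Q(f^{\oplus n})\ge\Omega\big(nQ(f)/\log^b(2nQ(f))\big)-O(n)$.*

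Braverman and Rao showed that correlated pointer jumping, $\mathsf{CPJ}(C,I)$, is complete for the classical direct sum question. Here $C\geq 2$ is the depth of the tree and $I$ bounds its divergence cost. We take the probabilities in an instance to have any fixed finite precision, and the error to be a constant.

**Corollary 4.** *$\mathsf{CPJ}(C,I)$ has an entanglement-assisted protocol that sends $O((I+1)\log^bC)$ qubits.*

Theorem 1 is proved in Sections 4 and 5, and the other results in Section 6.

### 2.2 Techniques

Our basic object is a *link*: a single message from Alice to Bob that is allowed to fail. Alice emits the message with an isometry $V$, and Bob absorbs it with the adjoint of an isometry $W$. We want the link to turn $\xi$ into $\tau$, but $V\xi$ and $W\tau$ will differ. We therefore write
$$V\xi+u=W\tau+v,$$
with $u$ orthogonal to the range of $V$ and $v$ orthogonal to the range of $W$. One can think of $v$ as the part on which Bob fails, and of $u$ as a correction fed in by Alice. A *repair* is a short interactive procedure that turns $v$ into $u$, and its *load* is $\|v\|^2$. The proof has four steps.

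1. Each qubit of the protocol, *in either direction*, is replaced by a link whose load is its information cost times a polylogarithm.
2. Adjacent links are joined. Loads add, but the two repairs run in superposition, so only the larger of their costs is paid.
3. The joined message is shortened by half, with no change in load. After $\log q$ repetitions of steps 2 and 3, one short link remains.
4. A link of load $w$ is turned into an ordinary protocol by running it and its repair about $w+1$ times.

The simplest case of step 3 is instructive. Let $V_c,W_c$ be the components of $V,W$ for the message $c$, and suppose $\sum V_cV_c^*\le1$ and $\sum W_cW_c^*\le1$. Take large Gaussian matrices $G_{z,c}$, where $z$ ranges over a small new alphabet. After normalization, the families $\sum_cV_c\otimes G_{z,c}$ and $\sum_cW_c\otimes G_{z,c}^T$ are again nearly isometries. On a maximally entangled state they act as the old link did, however long the old message was.

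In general Alice must first estimate how much the message changes the entropy of her system, and draw that much entanglement from a pool. This estimate disturbs the state by a small random rotation. So in step 1 we prepare repairs for all small rotations at once.

Several ingredients come from earlier work. The two isometries that reverse a message are those of Lin, Kim and Hsieh [LKH23], which dilate Petz recovery maps. The use of their rotations in a complex strip follows [Wil15, JRSWW18]. Our probes were suggested by the information odometer [BW15]. Step 3 is related to the symmetric proofs of state redistribution [Opp08, YBW08], and to the weighted circular variables and embezzlement used for Grothendieck inequalities [PS02, RV14]. The pool is an embezzling state [DH03, LTW13]. Step 4 ends with the transducer argument of Belovs, Jeffery and Yolcu [BY23, BJY24].

## 3 Preliminaries

**Notation.** Hilbert spaces are finite-dimensional, logarithms are base 2, and implied constants are absolute. We write $\|\cdot\|$ for the Euclidean and operator norms, and $\operatorname{Re}X=(X+X^*)/2$. Identity factors are omitted. Vectors may have an extra tensor factor $R$, the reference, on which no operator acts.

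### 3.1 Information Theory

Let $S$ denote von Neumann entropy. For a pure state on $ACBR$,
$$I(C;R|B)=I(C;R|A)=S(AC)-S(A)+S(CB)-S(B).\tag{1}$$
If $C$ is a qubit, this quantity lies in $[0,2]$. We also use the chain rule $I(C;R_1\dots R_n|B)=\sum_jI(C;R_j|BR_{<j})$.

### 3.2 Communication Complexity

A protocol starts with an input state purified by $R$, and a shared pure state independent of it. The players apply local unitaries and send single qubits in a fixed order. At the end they measure or discard registers.

We absorb the local unitaries into the way the spaces are factored. A protocol is then one vector $\psi\in\mathcal H\otimes R$ and a sequence of *cuts* $\mathcal H=\mathcal A_t\otimes\mathcal B_t$, $0\le t\le q$. For each $t\ge1$ we can write $\mathcal H=A\otimes C\otimes B$, with $C$ a qubit, so that cuts $t-1$ and $t$ are $AC|B$ and $A|CB$ in some order. Let $\psi_t$ denote $\psi$ divided between the players according to cut $t$. To simulate the protocol, it suffices to turn $\psi_0$ into $\psi_q$.

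**Definition 5** [Tou15]. Let $I_t=I(C;R|B)$ for the $t$-th qubit. The *information cost* is $I=\frac12\sum_tI_t$.

We also need a cost for operators that are not unitary. An *exchange* swaps a qubit of Alice's with a qubit of Bob's.

**Definition 6.** An operator $X$ between bipartite spaces is *$(\ell,\Lambda)$-cheap* if $X/\Lambda$ is a product of tensor products of local contractions and at most $\ell$ exchanges. We call $\ell$ the *cost* and $\Lambda$ the *scale*.

A direct sum $\bigoplus_j\mathcal A_j\otimes\mathcal B_j$ is viewed inside $(\bigoplus\mathcal A_j)\otimes(\bigoplus\mathcal B_j)$, so both players hold the label $j$. Operators on it are extended by zero.

**Lemma 7.** *Taking adjoints preserves cost and scale. Under products, costs add and scales multiply. If $X_1,\dots,X_k$ are $(\ell,\Lambda)$-cheap, then $\bigoplus X_j$ has cost $\ell+O(\log 2k)$ and scale $\Lambda$, even if only Alice holds the label. A sum $\sum c_jX_j$ has cost $\ell+O(\log 2k)$ and scale $\Lambda\sum|c_j|$.*

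*Proof.* The first two statements are immediate. For a direct sum, pad each $X_j$ to exactly $\ell$ exchanges. Each player applies the local contractions selected by the label, and the same exchanges serve every $j$. Copying, comparing and erasing labels costs $O(\log 2k)$. For a sum, prepare a label with amplitudes proportional to $\sqrt{|c_j|}$, apply the direct sum with the phases of the $c_j$, and project the label onto its initial state. ∎

In particular, a block matrix with a constant number of cheap blocks is cheap, with a constant loss in both parameters.

### 3.3 Gaussian Matrices

**Theorem 8** (Haagerup and Thorbjørnsen [HT99]). *Fix matrices $a_1,\dots,a_k$ of the same, possibly rectangular, shape. Let $T=\sum a_i\otimes Y_i$, where the $Y_i$ are $d\times d$ and have independent centered complex Gaussian entries of variance $1/d$. With probability tending to one as $d\to\infty$,*
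$$\|T\|\le\Big\|\sum a_i^*a_i\Big\|^{1/2}+\Big\|\sum a_ia_i^*\Big\|^{1/2}+o(1).$$
*If $\sum a_i^*a_i=1$ and $\|\sum a_ia_i^*\|\le\theta\le1$, then also $T^*T\ge(1-\sqrt\theta)^2-o(1)$.*

The two sums are $\mathbf E\,T^*T$ and $\mathbf E\,TT^*$. Replacing $a_i$ by $a_i(\sum a_j^*a_j)^{-1/2}$ gives the form we use most: if $\|\mathbf E\,T^*T-1\|\le\delta\le1/2$ and $\|\mathbf E\,TT^*\|\le\delta^2$, then $\|T^*T-1\|=O(\delta)$ with probability tending to one.

## 4 Links and Repairs

Fix $q$ and $\varepsilon$. For a sufficiently large constant $b_0$, set
$$L=\lceil b_0\log^2(q/\varepsilon)\rceil,\qquad \eta=2^{-L},\qquad M=2L^2,\qquad n_0=6M+1,\qquad \mathbb G=\tfrac{2\pi}{n_0}\mathbb Z.$$
Implied constants in the lemmas do not depend on $b_0$.

In each lemma of this section, the given objects have error at most some $\delta\in[\eta,\sqrt\eta]$. Their scales are at least 1, and their scales and loads are at most a fixed power of $qL$. A quantity is *negligible* if it is at most $(qL)^{O(1)}\delta$, and $x\approx y$ means that $\|x-y\|$ is negligible.

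A *weighted space* is a Hilbert space with a positive definite operator $\alpha=2^{-H}$. The eigenvalues of $H$ are *energies*. Let $a$ map one weighted space to another, with primes denoting the target. In the energy bases, each entry of $a$ has an energy change $\omega$, the final energy minus the initial one. Write $\phi(\omega)[a]$ for the result of multiplying each entry by $\phi(\omega)$. Two cases have their own notation:
$$a^s=e^{is\omega}[a]=e^{isH'}ae^{-isH},\qquad \tilde a=2^{\omega/2}[a]=\alpha'^{-1/2}a\,\alpha^{1/2}.$$
Fourier inversion gives $\phi(\omega)[a]=\frac1{2\pi}\int\hat\phi(s)a^s\,ds$. By Cauchy–Schwarz and Plancherel,
$$\|\phi(\omega)[a]\|\le(\|\phi\|_2+\|\phi'\|_2)\,\|a\|.\tag{2}$$
The same bound holds for a row or a column of operators.

**Definition 9.** A family $(V_c)_{c\in Z}$ is *admissible with error $\delta$* if
$$\Big\|\sum V_c^*V_c-1\Big\|\le\delta\qquad\text{and}\qquad\sum\tilde V_c\tilde V_c^*\le1+\delta .$$
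A *link* from $\mathcal A\otimes\mathcal B$ to $\mathcal A'\otimes\mathcal B'$ consists of two admissible families, $V_c:\mathcal A\to\mathcal A'$ and $W_c:\mathcal B'\to\mathcal B$, with the same *alphabet* $Z$. It has *bandwidth* $\Theta$ if all their nonzero entries have $|\omega|\le\Theta$.

The *middle space* is $\mathcal M=(\mathcal A'\otimes\mathbb C^Z)\otimes\mathcal B$. The near-isometries
$$V=\sum_c V_c\otimes|c\rangle\otimes1,\qquad W=\sum_c1\otimes|c\rangle\otimes W_c$$
map $\mathcal A\otimes\mathcal B$ and $\mathcal A'\otimes\mathcal B'$ into $\mathcal M$. Both are $(\lceil\log|Z|\rceil,1+\delta)$-cheap. The *operator* of the link is $W^*V$.

Three operations produce new links.

- The *composition* of link 1 followed by link 2 has families $V_{2,c_2}V_{1,c_1}$ and $W_{1,c_1}W_{2,c_2}$. Operators multiply, bandwidths add, and the error is $O(\delta)$.
- A *mixture* with probabilities $p_j$ has families $\sqrt{p_j}V_{j,c}$ and $\sqrt{p_j}W_{j,c}$. Its operator is the average of the operators.
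- The *rotation* by $s$ has families $V_c^s$ and $W_c^{-s}$.

The *trivial* link has one letter and $V=W=1$.

**Definition 10.** Let $\xi,\tau$ be unit vectors. A *repair* of a link for $(\xi,\tau)$, with cost $\ell$, scale $\Lambda$, load $w$ and error $\delta$, consists of an $(\ell,\Lambda)$-cheap operator $X$ on $\mathcal M$ and two vectors $m,m'$ of squared norm at most $1+w+\delta$. Put
$$u=m-V\xi,\quad v=m-W\tau,\quad u'=m'-V\xi,\quad v'=m'-W\tau.$$
We require, each to within $\delta$,
$$V^*m=\xi,\quad V^*m'=\xi,\quad W^*m=\tau,\quad W^*m'=\tau,\quad Xv=u,\quad X^*u'=v'.$$

It follows that $V^*u\approx0$, $W^*v\approx0$ and $\|u\|^2\approx\|v\|^2\approx\|m\|^2-1$, and likewise with primes. The second vector $m'$ is what lets us use an $X$ that is not unitary.

On a bipartite weighted space put $D=H_{\mathcal A}-H_{\mathcal B}$ and $\xi_\sigma=e^{-i\sigma D}\xi$. Message registers have energy zero. Rotation by $s$ turns $V$ and $W$ into $e^{isD}Ve^{-isD}$ and $e^{isD}We^{-isD}$. Since $e^{isD}$ is a local unitary, a repair for $(\xi_s,\tau_s)$ gives a repair of the rotated link for $(\xi,\tau)$, with the same parameters.

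We say that a link *carries $\xi$ to $\tau$ with radius $r$* if it has a repair, with the stated parameters, for $(\xi_\sigma,\tau_\sigma)$ whenever $\sigma\in\mathbb G$ and $|\sigma|\le r$.

### 4.1 Joining two links

**Lemma 11.** *Suppose two consecutive links, with alphabets of size at most $2^{3M}$, have repairs for $(\xi,\chi)$ and $(\chi,\tau)$ with cost $\ell$, scale $\Lambda$ and loads $w_1,w_2$. Then their composition has a repair for $(\xi,\tau)$ with cost $\ell+O(M)$, scale $(1+O(\delta))\Lambda$, load $w_1+w_2$ and negligible error.*

*Proof.* The new middle space $\mathcal M$ receives maps $V_2:\mathcal M_1\to\mathcal M$ and $W_1:\mathcal M_2\to\mathcal M$. They act on different registers, so $V_2W_1=W_1V_2$ and $V_2^*W_1=W_1V_2^*$. Set
$$m=V_2m_1+W_1m_2-V_2W_1\chi,$$
and define $m'$ in the same way. Then $V_2^*m\approx m_1$ and $W_1^*m\approx m_2$, so $V^*m\approx\xi$ and $W^*m\approx\tau$. Also
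$$u=V_2u_1+W_1u_2,\qquad v=V_2v_1+W_1v_2 .$$
Since $V_2^*u_2\approx0$, we get $\|u\|^2\approx\|u_1\|^2+\|u_2\|^2$, which bounds the load.

Define maps from $\mathcal M$ to $\mathcal M_1\oplus\mathcal M_2$ by
$$F_u=\begin{pmatrix}V_2^*\\ W_1^*(1-V_2V_2^*)\end{pmatrix},\qquad F_v=\begin{pmatrix}V_2^*(1-W_1W_1^*)\\ W_1^*\end{pmatrix}.$$
To implement $F_u$, Alice applies the local column $(V_2^*,\,1-V_2V_2^*)$, which has norm $1+O(\delta)$, and the players then apply $1\oplus W_1^*$. Thus $F_u$ is $(O(M),1+O(\delta))$-cheap. So is $F_v$, after the message register is passed to Bob and back.

From $V_2^*u_2\approx0$ and $W_1^*v_1\approx0$ we get
$$F_uu\approx u_1\oplus u_2,\quad F_u^*(u_1\oplus u_2)\approx u,\quad F_vv\approx v_1\oplus v_2,\quad F_v^*(v_1\oplus v_2)\approx v.$$
All of this also holds with primes. Hence $X=F_u^*(X_1\oplus X_2)F_v$ satisfies $Xv\approx u$ and $X^*u'\approx v'$. Lemma 7 gives its cost and scale. ∎

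### 4.2 Shortening the message

**Lemma 12.** *Suppose $k\le q$ consecutive links carry $\xi^{(i-1)}$ to $\xi^{(i)}$, for $1\le i\le k$, with radius $r\in[1/L,1]$, cost $\ell$ and scale $\Lambda$. Suppose they have bandwidth $2M$ and alphabets of size at most $2^{6M}$.*

*Then the spaces can be tensored with further weighted spaces, containing a shared state $\Omega$, so that there are consecutive links of bandwidth $M$ and alphabet size $2^{3M}$ that carry $\xi^{(i-1)}\otimes\Omega$ to $\xi^{(i)}\otimes\Omega$. They have radius $r-1/L$, cost $\ell+O(M)$, scale $(1+O(\delta))\Lambda$, the same loads, and negligible errors.*

*Proof.* Consider the $i$-th link, and call its vectors $\xi,\tau$.

**Step 1: attach an estimate of the energy change.** Let $g$ be a positive multiple of the $L$-fold convolution of the uniform density on $[-2L,2L]$. It is even and supported in $[-M,M]$, and $\hat g(s)=\hat g(0)\big(\frac{\sin 2Ls}{2Ls}\big)^L$. For $s\in\mathbb G$ put $\gamma_s=\hat g(s)/\sqrt{n_0}$, and choose the multiple so that $\sum_{|s|\le1/L}\gamma_s^2=1$. Then $\hat g(0)\le\sqrt{n_0}$ and $\sum_{|s|>1/L}|\gamma_s|=O(M\eta)$.

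For integers $|n|\le3M$, define
$$\bar V_{c,n}=g(\omega-n)[V_c],\qquad \bar W_{c,n}=g(\omega+n)[W_c].$$
If $|\omega|\le2M$, then $g$ agrees with its $n_0$-periodization at $\omega-n$. The Fourier series of the periodization gives
$$\sum_ng(\omega-n)|n\rangle=\sum_{s\in\mathbb G}\gamma_se^{is\omega}|\hat s\rangle,\qquad|\hat s\rangle=n_0^{-1/2}\sum_ne^{-isn}|n\rangle .$$
The vectors $|\hat s\rangle$ with $|s|\le1/L$ are orthonormal. The other terms contribute negligibly, both to the columns $\bar V,\bar W$ and to the rows of their tilde versions. So, up to negligible error and a change of basis in the alphabet, $(\bar V,\bar W)$ is the mixture of the rotations by $s$, $|s|\le 1/L$, with probabilities $\gamma_s^2$. In particular it is a link.

Let $\sigma\in\mathbb G$ with $|\sigma|\le r-1/L$. Each of these rotations has a repair $(X_s,m_s,m_s')$ for $(\xi_\sigma,\tau_\sigma)$. Therefore
$$X=\sum_s|\hat s\rangle\langle\hat s|\otimes X_s,\qquad m=\sum_s\gamma_s|\hat s\rangle m_s,\qquad m'=\sum_s\gamma_s|\hat s\rangle m'_s\tag{3}$$
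is a repair of $(\bar V,\bar W)$ for that pair. It has the same scale and load, and cost $\ell+O(\log M)$.

The functions $\phi(x)=2^{\pm x/2}g(x)$ satisfy $\|\phi\|_2+\|\phi'\|_2\le L^{O(1)}2^{M/2}\le2^M$. Applying (2) to the row $(\tilde V_c)$ and to the column $(V_c)$ gives
$$\Big\|\sum_c\bar V_{c,n}\bar V_{c,n}^*\Big\|\le2\cdot4^M2^{-n},\qquad\Big\|\sum_c\tilde{\bar V}_{c,n}^*\tilde{\bar V}_{c,n}\Big\|\le2\cdot4^M2^{n}.\tag{4}$$
The same holds for $\bar W$, with $-n$ in place of $n$.

**Step 2: replace the alphabet.** Let $E_h$ be a space of dimension $d_h=d\,2^h$ and energy $h$, where $d$ is a large power of two. Let $\Phi_h$ be the maximally entangled state on $E_h\otimes E_h$. Put $h_0=M/\eta^2$ and
$$\Omega=(2h_0+1)^{-1/2}\sum_{|h|\le h_0}\Phi_h .$$
Then $D\Omega=0$. At position $j\in\{0,\dots,k\}$, we tensor Alice's space with the pool $\bigoplus_{|h|\le h_0+3Mj}E_h$, and Bob's with the pool $\bigoplus_{|h|\le h_0+3M(k-j)}E_h$.

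Let $z$ range over $2^{3M}$ letters. Let $G_{z,c,n,h}:E_h\to E_{h-n}$ have independent standard complex Gaussian entries. Define
$$V^+_z=\sum_{c,n,h}\bar V_{c,n}\otimes\frac{G_{z,c,n,h}}{\sqrt{2^{3M}d_{h-n}}},\qquad W^+_z=\sum_{c,n,h}\bar W_{c,n}\otimes\frac{G^T_{z,c,n,h}}{\sqrt{2^{3M}d_h}} .$$
Each sum contains the terms whose domain lies in the source pool. Their ranges then lie in the target pool. The total energy changes are $\omega-n$ and $\omega+n$, so the bandwidth is $M$.

Cutting the Gaussian matrices into equal square blocks puts these operators in the form of Theorem 8. Set $\theta=2n_02^{-M}$, which is far smaller than $\eta^4$. Since $\mathbf E\,G^*G=d_{h-n}$ and $\mathbf E\,GG^*=2^nd_{h-n}$, the first bound in (4) gives
$$\mathbf E\,V^{+*}V^+=\bar V^*\bar V\approx1,\qquad\|\mathbf E\,V^+V^{+*}\|\le\theta.$$
Next, $\tilde V^+_z=\sum\tilde{\bar V}_{c,n}\otimes G_{z,c,n,h}/\sqrt{2^{3M}d_h}$. Let $T$ be the row of these operators. Then $\|\mathbf E\,TT^*\|\le\|\sum\tilde{\bar V}_{c,n}\tilde{\bar V}_{c,n}^*\|$, which exceeds 1 only negligibly. The second bound in (4) gives $\|\mathbf E\,T^*T\|\le\theta$. By Theorem 8, $V^+$ is admissible with negligible error, with probability tending to one as $d\to\infty$. The argument for $W^+$ is symmetric.

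**Step 3: compare the middle spaces.** Write $\operatorname{vec}G=\sum G_{ab}|a\rangle|b\rangle$, with the first factor held by Alice. By the law of large numbers, the vectors
$$e_{c,n,h}=(2^{3M}d_hd_{h-n})^{-1/2}\sum_z|z\rangle\operatorname{vec}G_{z,c,n,h}$$
become orthonormal as $d\to\infty$. Define
$$\Gamma|c,n\rangle=\frac{\sum_{|h|\le h_0}e_{c,n,h}}{\sqrt{2h_0+1}},\qquad\Gamma'|c,n\rangle=\frac{\sum_{|h-n|\le h_0}e_{c,n,h}}{\sqrt{2h_0+1}} .$$
Then $\Gamma^*\Gamma\to1$ and $\|\Gamma-\Gamma'\|^2\le6M/(2h_0+1)+o(1)$, so $\Gamma\approx\Gamma'$. The definitions give, for all $x$,
$$V^+(x\otimes\Omega)=\Gamma\bar Vx,\qquad W^+(x\otimes\Omega)=\Gamma'\bar Wx.\tag{5}$$
We also need the following, for each vector $m$ or $m'$ in (3):
$$V^{+*}\Gamma m\approx\bar V^*m\otimes\Omega,\qquad W^{+*}\Gamma'm\approx\bar W^*m\otimes\Omega.\tag{6}$$

In each case the right side is the expectation of the left. To bound the variance, list the scalar Gaussians as $g_\iota$, and write $V^+=\sum g_\iota a_\iota$ and $\Gamma m=\sum g_\iota x_\iota$. The variables $\bar g_\iota g_{\iota'}-\mathbf E\,\bar g_\iota g_{\iota'}$ are orthonormal, so the variance is
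$$\sum_{\iota,\iota'}\|a_\iota^*x_{\iota'}\|^2\le\|\mathbf E\,V^+V^{+*}\|\cdot\mathbf E\|\Gamma m\|^2\le\theta\|m\|^2 .$$
The same holds for $W^+$. There are $O(n_0)$ vectors to consider, and each deviation exceeds $\eta\|m\|$ with probability at most $\theta/\eta^2$. So (6) holds for all of them with probability at least $1/2$.

**Step 4: implement $\Gamma$.** Identify $E_h$ with $E_{h-4M}\otimes\mathbb C^{2^{4M}}$, and let $\Omega'=(2h_0+1)^{-1/2}\sum_{|h|\le h_0}\Phi_{h-4M}$. For $|h|\le h_0$ and $x\in E_{h-4M}$, define a local map of Alice's by
$$T'(|c,n\rangle\otimes x)=(2^{7M}d_{h-n})^{-1/2}\sum_{z,j}|z\rangle\otimes G_{z,c,n,h}(x\otimes|j\rangle)\otimes|j\rangle .$$
Here $\mathbf E\,T'^*T'=1$ and $\|\mathbf E\,T'T'^*\|\le\sum_{c,n}2^{n-11M}\le\theta$. By Theorem 8, $\|T'^*T'-1\|=O(\eta)$ with probability tending to one.

Let $\hat\Gamma$ apply $T'$ and then send the last $4M$ qubits to Bob, who joins them to his $E_{h-4M}$. This near-isometry is $(4M,1+O(\eta))$-cheap, and $\hat\Gamma(x\otimes\Omega')=\Gamma x$.

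Fix a large $d$, common to all the links, and Gaussian matrices with all the properties above. The new repair is
$$X^+=\hat\Gamma(X\otimes1)\hat\Gamma^*,\qquad m^+=\Gamma m,\qquad m'^+=\Gamma m'.$$
The first four equations of Definition 10 follow from (6). By (5), the new vectors $u,v,u',v'$ are negligibly far from the images of the old ones under $\Gamma$. Since $X^+\Gamma\approx\Gamma X$ and $X^{+*}\Gamma\approx\Gamma X^*$, the last two equations follow. The load is unchanged because $\Gamma$ is a near-isometry. ∎

### 4.3 From a repair to a protocol

**Lemma 13.** *Suppose a link with at most $2^{3M}$ letters has a repair for $(\xi,\tau)$ with cost $\ell$, scale $\Lambda$ and load $w$. Then $\xi$ can be turned into $\tau$, within trace distance $\varepsilon$, by a protocol that sends $O(\varepsilon^{-2}\Lambda(w+1)(\ell+M))$ qubits.*

*Proof.* Let $\mathcal H_{\rm in},\mathcal H_{\rm out}$ be the two ends of the link. Define $T:\mathcal H_{\rm in}\oplus\mathcal M\to\mathcal H_{\rm out}\oplus\mathcal M$ by
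$$T=\begin{pmatrix}W^*\\1-WW^*\end{pmatrix}\begin{pmatrix}V&(1-VV^*)X\end{pmatrix}-\begin{pmatrix}0&0\\0&1\end{pmatrix}.$$
Put $p=\xi\oplus v$ and $p'=\tau\oplus v'$. Definition 10 gives
$$Tp\approx\tau\oplus0,\qquad T^*p'\approx\xi\oplus0 .$$

By Lemma 7, $T$ has cost $\ell+O(M)$ and scale $1/\lambda=O(\Lambda)$, where we may take $\lambda\le1/2$. Dilate each local contraction to a unitary, using fresh ancillas. This gives a unitary protocol $U$ on a workspace, with $\Pi'U\Pi=\lambda T$. Here $\Pi$ and $\Pi'$ project onto the domain and target of $T$, with the ancillas zero.

Add copies of $\mathcal H_{\rm in}$ and $\mathcal H_{\rm out}$ to the workspace as direct summands, and call them the input and output *slots*. Suppose the input slot holds $2\sqrt\lambda\,\xi$, the output slot holds $0$, and the workspace holds $p+U^*p'$. The following four unitary steps have the stated effects, up to negligible error.

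1. Apply $U$ to the workspace. It now holds $Up+p'$, whose projection under $\Pi'$ is $(1+\lambda)\tau\oplus v'$.
2. Apply $2\Pi'-1$ to the workspace. Then mix the summand $\mathcal H_{\rm out}$ of the target with the output slot, by the plane rotation that takes $(1+\lambda,0)$ to $(1-\lambda,2\sqrt\lambda)$. The output slot holds $2\sqrt\lambda\,\tau$, and the workspace holds $p'-Up$.
3. Apply $-U^*$ to the workspace. It holds $p-U^*p'$, whose projection under $\Pi$ is $(1-\lambda)\xi\oplus v$.
4. Apply $2\Pi-1$ to the workspace. Then mix the summand $\mathcal H_{\rm in}$ of the domain with the input slot, by the inverse rotation. The input slot holds $0$, and the workspace again holds $p+U^*p'$.

We thus have a unitary that maps $\xi\oplus0\oplus y$ to $0\oplus\tau\oplus y$, up to negligible error. Here $y=(p+U^*p')/(2\sqrt\lambda)$, so $\|y\|^2=O(\Lambda(w+1))$.

We finish as in [BY23, BJY24]. Take $k=\lceil16\|y\|^2/\varepsilon^2\rceil+1$ pairs of slots. Using a shared label in uniform superposition, place $\xi/\sqrt k$ in each input slot. Apply the four steps to each pair in turn, always with the same workspace.

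If the workspace initially held $y/\sqrt k$, it would end holding $y/\sqrt k$, and every output slot would hold $\tau/\sqrt k$. In fact it starts at $0$. By unitarity, the final state is within
$$2\|y\|/\sqrt k+\sqrt k\,(qL)^{O(1)}\sqrt\eta\le\varepsilon$$
of $\tau$ tensored with a fixed state of the labels and ancillas.

Each reflection and rotation acts only on the labels, controlled by $O(1)$ bits that the players compute locally and then uncompute. So it costs $O(\log k)=O(M)$ qubits, and the total is $O(k(\ell+M))$. ∎

## 5 Proof of Theorem 1

It remains to choose weights for the spaces of the protocol, and to build a link for each qubit.

### 5.1 Choosing the weights

The natural weights are the reduced states of $\psi$. These may be singular, so we perturb them.

**Lemma 14.** *Let $\rho_t$ be the state of $\mathcal A_t$. There are positive definite $\alpha_t\ge\rho_t$ with $\operatorname{tr}\alpha_t\le1+O(\eta)$ such that, whenever $A$ and $AC$ are Alice's spaces at adjacent times,*
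$$(1+\eta)^{-1}\alpha_A\le\operatorname{tr}_C\alpha_{AC}\le(1+\eta)\alpha_A,\qquad\|\alpha_{AC}\alpha_A^{-1}\|,\ \|\alpha_{AC}^{-1}\alpha_A\|\le2^{O(L)}.\tag{7}$$
*There are weights $\beta_t$ for Bob with the same properties.*

*Proof.* For adjacent $s,t$, let $\mathcal E_{s\to t}$ trace out $C$ or append a maximally mixed qubit, as appropriate. For other $s,t$, compose these maps along the path, with $\mathcal E_{t\to t}$ the identity. Call a family $(x_t)$ *consistent* if $\operatorname{tr}_Cx_{AC}=x_A$ for every adjacent pair. The family $(\rho_t)$ is consistent, and so is $(\mathcal E_{s\to t}(y))_t$ for any $s$ and $y$.

Define $(\mathcal Sx)_t=\sum_{s=t\pm1}\mathcal E_{s\to t}(x_s)$, and let $\vartheta=\eta^2/(16(q+1))$. For a positive family $x$, put
$$\mathcal R(x)=\Big(\sum_{j\ge0}\vartheta^{2j}\mathcal S^j(x^2)\Big)^{1/2}\ge x .$$
The function $\operatorname{tr}\sqrt{\,\cdot\,}$ is subadditive on positive operators, and $\operatorname{tr}\sqrt{\mathcal E_{s\to t}(y)}\le2\operatorname{tr}\sqrt y$ for adjacent $s,t$. So if every $x_t$ has trace at most 2,
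$$\sum_t\operatorname{tr}(\mathcal R(x)_t-x_t)\le2(q+1)\sum_{j\ge1}(4\vartheta)^j\le\eta^2 .$$
Hence the continuous map
$$x\mapsto\Big(\rho_t+\frac{\eta}{\dim\mathcal A_t}+\frac1\eta\sum_s\mathcal E_{s\to t}\big(\mathcal R(x)_s-x_s\big)\Big)_t$$
sends the positive families with all traces at most 2 to positive families with all traces at most $1+2\eta$. By Brouwer's theorem it has a fixed point $x$. This $x$ is consistent and positive definite, and satisfies $x\ge\rho$ and $x\ge(\mathcal R(x)-x)/\eta$.

Set $\alpha=\mathcal R(x)$. Then $x\le\alpha\le(1+\eta)x$, which gives everything except the norm bounds. For those, use $\alpha^2\ge\vartheta^2\mathcal S(\alpha^2)$, and the inequality $y\le2\operatorname{tr}_C(y)\otimes1$ for $y\ge0$. They give $\alpha_{AC}^2\ge\vartheta^2\alpha_A^2/2$ and $\alpha_A^2\ge\vartheta^2\alpha_{AC}^2/2$. So both norms are at most $\sqrt2/\vartheta$. ∎

Monotonicity of the logarithm and nonnegativity of relative entropy give
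$$0\le\operatorname{tr}\rho_t\log\alpha_t+S(\rho_t)\le\log\operatorname{tr}\alpha_t=O(\eta).\tag{8}$$

### 5.2 A link for one qubit

**Lemma 15.** *For each $t$ there is a link from cut $t-1$ to cut $t$, with bandwidth $M$ and at most $2^{3M}$ letters, that carries $\psi_{t-1}$ to $\psi_t$ with radius $1$, cost $O(L)$, scale $L^{O(1)}$ and load $L^{O(1)}I_t$. All errors are at most $(qL)^{O(1)}\eta$.*

*Proof.* In this proof $\delta=\eta$, and *easy* means $(O(L),L^{O(1)})$-cheap. Call $AC|B$ cut 0 and $A|CB$ cut 1. They differ by one qubit, so easiness does not depend on which of them is used for $\mathcal H$. Define operators on $\mathcal H$ by
$$\Delta_0=\alpha_{AC}\otimes\beta_B^{-1},\qquad\Delta_1=\alpha_A\otimes\beta_{CB}^{-1},$$
$$K(z)=\Delta_0^z\Delta_1^{-z}=(\alpha_{AC}^z\alpha_A^{-z})(\beta_B^{-z}\beta_{CB}^z).$$
Thus $\Delta_j=2^{-D}$ at cut $j$. By (7) and the three lines theorem,
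$$\|K(z)\|\le2^{O(L)}\qquad\text{for }|\operatorname{Re}z|\le1.\tag{9}$$

**Two basic links.** Let $J_c$ append the qubit $|c\rangle$. The link $\mathsf I$, from cut 0 to cut 1, has $V_c=J_c^*$ and $W_c=J_c^*$. Its operator is $1$. The link $\mathsf P$, from cut 1 to cut 0, has
$$V_c=\alpha_{AC}^{1/2}J_c\,\alpha_A^{-1/2},\qquad W_c=\beta_{CB}^{1/2}J_c\,\beta_B^{-1/2}.$$
Its operator is $K(1/2)$. By (7), both links have error at most $\eta$. In particular $\|K\|\le1+\eta$ on the boundary of the strip $0\le\operatorname{Re}z\le1/2$.

To limit the bandwidth, take a cutoff $\chi(\omega)$ that is $1$ for $|\omega|\le M/5-1$, is $0$ for $|\omega|\ge M/5$, and is linear in between. Each operator above, and its tilde version, is $2^{a\omega}[J_c]$ or the adjoint of this, with $a\in\{0,-1/2\}$. Splitting according to the sign of $\omega$,
$$(1-\chi)2^{a\omega}=\phi_+2^{\omega}+\phi_-2^{-\omega},\qquad\|\phi_\pm\|_2+\|\phi_\pm'\|_2=O(2^{-M/10}).$$
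By (7), $\|2^{\pm\omega}[J_c]\|\le2^{O(L)}$. So (2) shows that the cutoff changes all these operators by at most $\eta$. From now on $\mathsf I$ and $\mathsf P$ denote the truncated links, which have bandwidth $M/5$.

Rotation by $-k\ln2$ turns their operators into $K(ik)^*$ and $K(1/2+ik)$, up to $O(\eta)$. So each point of the boundary of the strip corresponds to a link.

The map $\varphi(z)=\tan\pi(z-1/4)$ takes the strip onto the unit disk. The uniform measure on the circle corresponds to the measure $\nu$ with density $1/\cosh(2\pi\operatorname{Im}\zeta)$ on each boundary line. Round $\operatorname{Im}\zeta$ to the nearest point of a grid of $2^{O(L)}$ points in $[-L,L]$, and let $\bar\nu$ be the image of $\nu$. By (9) and Cauchy's estimate, we may choose the grid so that rounding changes $K$, or any vertical translate of $K$, by $O(\eta)$ on $\nu$-average. Also $\int e^{2\pi|\operatorname{Im}\zeta|}d\bar\nu=O(L)$.

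Let $\bar{\mathsf I}$ and $\bar{\mathsf P}$ be the mixtures of the rotations of $\mathsf I$ and $\mathsf P$, with probabilities $2\bar\nu$ on the respective lines. For every link in this proof, both $V$ and $W$ are defined on $\mathcal H$. Call $V-W$ the *defect* of the link, and note that $(V-W)^*(V-W)\approx2\operatorname{Re}(1-W^*V)$.

Let $N$ be the column formed by the defects of $\bar{\mathsf I}$ and $\bar{\mathsf P}$. It is easy. If a function $\kappa$ with $|\kappa|\le L^{O(1)}$ acts by multiplication on the mixture label, then
$$N^*\kappa N\approx4\int\kappa(\zeta)\operatorname{Re}(1-K(\zeta))\,d\bar\nu(\zeta).\tag{10}$$

Call an operator *tame* if it is $\approx1+N^*YN$ for an easy $Y$. Adjoints of tame operators are tame, and so are averages and products of a constant number of them. For products, this follows from
$$(1+N^*YN)(1+N^*Y'N)=1+N^*(Y+Y'+YNN^*Y')N.$$

**Claim 16.** *If $\mu$ is a probability measure on the boundary with $\int e^{2\pi|\operatorname{Im}\zeta|}d\mu=O(L)$, then $\int K\,d\mu$ is tame.*

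*Proof.* Let $F=1-K$. For $z$ inside the strip, the Schwarz integral formula says
$$F(z)=i\operatorname{Im}F(1/4)+\int\frac{\varphi(\zeta)+\varphi(z)}{\varphi(\zeta)-\varphi(z)}\operatorname{Re}F(\zeta)\,d\nu(\zeta).\tag{11}$$
We extend this approximately to a boundary point $\zeta_0$, with a bounded kernel.

Let $z_0=1/4+i\operatorname{Im}\zeta_0$. By (9), $\|F\|\le2^{O(L)}$ on the disk of radius $3/4$ about $z_0$. So the Taylor polynomial at $z_0$ of some degree $J=O(L)$ gives $F(\zeta_0)$ to within $\eta$. By Cauchy's formula, the value of this polynomial at $\zeta_0$ is the mean of $p(z)F(z)$ over the circle $|z-z_0|=(1-1/J)/4$, where
$$p(z)=\sum_{j=0}^J\Big(\frac{\zeta_0-z_0}{z-z_0}\Big)^j.$$
On that circle $|p|=O(L)$, and $p$ has mean 1. The identity
$$1-|\varphi(\tfrac14+x+iy)|^2=\frac{2\cos2\pi x}{\cosh2\pi y+\cos2\pi x}$$
shows that the kernel in (11) is $O(Le^{2\pi|\operatorname{Im}\zeta_0|})$ there. Hence, to within $\eta$, $F(\zeta_0)$ is given by (11) with a kernel bounded by $O(L^2e^{2\pi|\operatorname{Im}\zeta_0|})$.

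Average this formula over $\zeta_0\sim\mu$, and subtract the formula for $\zeta_0=0$. The constant term cancels and $F(0)=0$. Thus $\int F\,d\mu\approx\int\kappa\operatorname{Re}F\,d\nu$ with $|\kappa|=O(L^3)$. Now round $\zeta$, replace $\kappa$ by its average on each rounding cell, and apply (10). ∎

In particular, the operators of $\mathsf I,\mathsf P,\bar{\mathsf I},\bar{\mathsf P}$ are tame, and so is $K(ik)$ for $|k|\le2$. The next claim is where the information cost enters.

**Claim 17.** *Let $|k|\le2$ and $x_j=\Delta_j^{ik}\psi$. Then $\|Nx_j\|^2\le L^{O(1)}I_t$ for $j=0,1$, up to a negligible term.*

*Proof.* Write $\langle\cdot\rangle$ for expectation in $\psi$. The function $h(z)=\operatorname{Re}(1-\langle K(z)\rangle+2\eta z)$ is bounded and harmonic on the strip. It is nonnegative on the boundary, and therefore on the whole strip. We have $h(0)=0$. By (1) and (8), its derivative at $0$ along the real axis is
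$$\langle\ln\Delta_1-\ln\Delta_0\rangle+2\eta=I_t\ln2+O(\eta).$$
Harnack's inequality on the disk gives $h(x)\ge\tan(\pi x)\,h(1/4)$ for $0<x<1/4$. Letting $x\to0$, we obtain
$$\int h\,d\nu=h(1/4)=O(I_t+\eta).$$
A vertical translation by $k$ changes the density of $\nu$ by at most a constant factor. Hence
$$\int\operatorname{Re}\big(1-\langle K(\zeta-ik)\rangle\big)\,d\bar\nu\le O(I_t+\eta).\tag{12}$$

We suppress negligible terms from here on. For $k=0$, (10) and (12) give $\|N\psi\|^2=O(I_t)$. Since $K(-ik)$ is tame,
$$\|x_0-x_1\|^2=2\operatorname{Re}\langle1-K(-ik)\rangle\le L^{O(1)}I_t .$$
Finally, $\langle x_0|K(\zeta)|x_1\rangle=\langle K(\zeta-ik)\rangle$. So (12) bounds both $\|Vx_0-Wx_1\|^2$ for $\bar{\mathsf I}$ and $\|Vx_1-Wx_0\|^2$ for $\bar{\mathsf P}$ by $O(I_t)$. The triangle inequality finishes the proof. ∎

A repair must work from the part of the state on which a link fails. We now build links, called *probes*, from whose failures $N$ can be extracted.

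**Claim 18.** *At each of the two cuts there is a link $(V,W)$ from that cut to itself, with bandwidth $2M/5$, $2^{O(L)}$ letters and a tame operator, and there are easy $y,y'$ with*
$$yW=0,\qquad y'V=0,\qquad yV\approx N\approx y'W .$$

*Proof.* At cut 0, take the uniform mixture of the trivial link, $\mathsf I$ followed by $\bar{\mathsf P}$, and $\bar{\mathsf I}$ followed by $\bar{\mathsf P}$. At cut 1, reverse the order in both compositions.

The defect of a composition is
$$V_2V_1-W_1W_2=V_2(V_1-W_1)+W_1(V_2-W_2).$$
Since $V_2$ and $W_1$ are easy near-isometries, either defect on the right can be recovered from the other two defects by easy left multiplications. The defect of $\mathsf I$ is $\approx0$. So the second component of the mixture yields the defect of $\bar{\mathsf P}$, and the third then yields that of $\bar{\mathsf I}$. Thus $N\approx Y(V-W)$ for an easy $Y$.

Let $e$ be $\sqrt3$ times the projection of $\mathcal M$ onto the trivial component, so that $eV=eW=1$. Take $y=Y(1-We)$ and $y'=Y(Ve-1)$. ∎

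**The link and its repair.** We compose three links, numbered 1, 2, 3:

1. the probe at the cut before the qubit is sent;
2. $\mathsf I$ if Alice sends the qubit, and $\mathsf P$ if Bob does;
3. the probe at the cut after the qubit is sent.

The result has $V=V_3V_2V_1$ and $W=W_1W_2W_3$. It has bandwidth $M$ and $2^{O(L)}\le2^{3M}$ letters, and $W^*V$ is tame. Put
$$Y_1=y_1(V_3V_2)^*,\qquad Y_3=y_3'(W_1W_2)^*.$$
Then $Y_1V\approx N\approx Y_3W$. The maps $W_1$ and $(V_3V_2)^*$ act on different registers, and $y_1W_1=0$. It follows that $Y_1W=0$ and $Y_1Y_3^*=0$. Similarly $Y_3V=0$.

Let $|\sigma|\le1$ and $k=\sigma/\ln2$. The pair $(\xi,\tau)$ to be repaired is $(x_0,x_1)$ or $(x_1,x_0)$. So $\tau=U\xi$, where $U$ is the tame unitary $K(ik)^*$ or $K(ik)$. Hence $U-W^*V\approx N^*YN$ for an easy $Y$. Set $X=Y_3^*YY_1$. Then
$$V^*X=0,\qquad XW=0,\qquad X^2=0,\qquad W^*(1+X)V\approx U .$$

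Take $m=(1+X)V\xi$ and $m'=(1+X^*)W\tau$. These identities give $V^*m\approx\xi$, $W^*m\approx\tau$ and $Xv=XV\xi=u$. Their adjoints give the three equations for $m'$. Finally,
$$\|m\|^2\approx1+\|Y_3^*YN\xi\|^2,\qquad\|m'\|^2\approx1+\|Y_1^*Y^*N\tau\|^2,$$
so Claim 17 bounds the load. ∎

### 5.3 Completing the proof

Take the links of Lemma 15, and append trivial links until their number is a power of two. A trivial link has the repair $X=0$, $m=m'=\xi$, of load zero. Repeat the following until one link remains.

1. Join the links in pairs, applying Lemma 11 for each $\sigma$ within the current radius.
2. Shorten the resulting links by Lemma 12.

There are $\lceil\log q\rceil\le L$ iterations, so the radius never becomes negative. Each iteration multiplies the errors by $(qL)^{O(1)}$, multiplies the scale by $1+O(\delta)$, adds $O(M)$ to the cost, and preserves the total load. If $b_0$ is large enough, the errors stay below
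$$(qL)^{O(\log2q)}\eta\le\sqrt\eta ,$$
and the scale at most doubles overall. The total load is $L^{O(1)}I\le L^{O(1)}q$. So the standing assumptions of Section 4 hold at every iteration.

The last link carries $\psi_0\otimes\Omega_{\rm all}$ to $\psi_q\otimes\Omega_{\rm all}$, where $\Omega_{\rm all}$ is the product of the pool states. Its cost and scale are $L^{O(1)}$, and its load is $L^{O(1)}I$. The players share $\Omega_{\rm all}$ in advance and run the protocol of Lemma 13, which sends $\varepsilon^{-2}(I+1)L^{O(1)}$ qubits. They then discard the extra registers and produce their outputs as in $\pi$. ∎

**Remark 19.** The simulation uses a finite but very large entangled state, and we make no claim about its computational efficiency. It sends qubits even when $\pi$ is classical.

## 6 Applications

### 6.1 The direct sum theorem

*Proof of Theorem 2.* We use the embedding argument of [Tou15]. Take a $q$-qubit protocol for $n$ inputs drawn from $\mu$, with error at most $\rho$ in each coordinate. Purify the $j$-th input as
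$$\sum_{x,y}\sqrt{\mu(x,y)}\,|x\rangle|y\rangle|x,y\rangle_{R_j}.$$
Let $\pi_j$ be the protocol for one input that places this input in coordinate $j$. The other purified inputs are part of the shared entanglement, with $R_{<j}$ given to Bob and $R_{>j}$ given to Alice. Then $\pi_j$ has error at most $\rho$.

Consider a transmitted qubit $C$, and let $B$ be Bob's other registers in the original protocol. By (1), the qubit contributes $\frac12I(C;R_j|BR_{<j})$ to the information cost of $\pi_j$, whichever way it travels. By the chain rule, these contributions sum over $j$ to at most 1. So some $\pi_j$ has information cost at most $q/n$. Whether the answer is correct is decided by measuring the output and $R_j$. Hence compressing $\pi_j$ by Theorem 1 adds at most $\varepsilon$ to its error. This proves the distributional statement.

If $Q^n_\rho(f)\le q$, apply this to every $\mu$, with $\varepsilon/2$ in place of $\varepsilon$. The error vectors of protocols with a given number of exchanges form a convex set, because the players have shared randomness. The minimax theorem then gives one protocol with error at most $\rho+\varepsilon$ on every legal input.

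Now let $f$ be a function with $Q(f)\ge1$, and let $q=Q^n(f)\le nQ(f)$. There are legal inputs $(x,y)$ and $(x',y)$ with different values. So the protocol for $n$ copies can convey $n$ random bits to Bob, each with error at most $1/3$. This forces $q=\Omega(n)$, since each qubit raises Bob's information by at most 2 [CDNT98]. Take $\varepsilon=1/15$, and reduce the error from $2/5$ to $1/3$ by a majority vote. This gives $Q(f)=O\big((q/n)\log^b(2nQ(f))\big)$. ∎

### 6.2 Parities

*Proof of Corollary 3.* We use the Fourier sampling idea of [CDNT98]. The players share $2^{-n/2}\sum_{s\in\{0,1\}^n}|s\rangle|s\rangle$, and replace each input with $s_j=0$ by a fixed legal input. They run a protocol for $f^{\oplus n}$ with error $1/100$. Bob applies its answer as a sign, correcting for the fixed inputs, and they run the protocol backwards.

The state is now within $1/5$ of
$$2^{-n/2}\sum_s(-1)^{\sum_js_jf(x_j,y_j)}|s\rangle|s\rangle .$$
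These states are orthogonal for different vectors of values. Alice sends her $n$ qubits, and Bob recovers all the values with error at most $1/25$. Hence $Q^n(f)\le O(Q(f^{\oplus n}))+n$, and Theorem 2 applies. ∎

### 6.3 Correlated pointer jumping

In $\mathsf{CPJ}(C,I)$, each player has a distribution on the two children of every node of a tree of depth $C$. The correct path follows the distribution $p$ of each node's owner. If $p'$ denotes the other player's distribution, the expected sum of $\log(p/p')$ along the path is at most $I$. The players must output the label that the resulting leaf has with high probability.

*Proof of Corollary 4.* Fix a distribution on inputs $(X,Y)$. The players walk down the tree coherently: the owner prepares $\sum_c\sqrt{p(c)}|c,c\rangle$ and sends one of the two qubits.

Let $T$ be the path so far and $Z$ the next bit, and suppose Alice is the owner. In (1), $S(CB)-S(B)=H(Z|Y,T)$ and $S(AC)-S(A)=-H(Z|X,T)$, where $H$ is now Shannon entropy. Since $p'$ is determined by $Y$ and $T$, this gives $I_t\le\mathbf E\log(p(Z)/p'(Z))$. The same holds for Bob's nodes. So the information cost is at most $I/2$. Apply Theorem 1, followed by the minimax argument of Section 6.1. ∎
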